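# Routing Everyone at Once: Loads, Matrix Products, and Multicommodity Flow in Subcubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the maximum concurrent flow problem: route a full origin–destination matrix through a capacitated network with $n$ vertices and $m$ edges at minimum congestion. With many commodities, the fastest known approximation schemes need time of order $mn$, which is cubic on dense networks, even when only the optimal value is wanted. We go below this barrier. Our starting point is a device from online traffic assignment: exponential weights factorize, so the loads of a flow can be computed and averaged without writing the flow down. We show how to obtain these loads for all commodities at once from a few matrix products. With $\omega<2.372$ the exponent of matrix multiplication, this gives randomized $(1+\varepsilon)$-approximation algorithms that (*i*) take time $n^{\omega+o(1)}\varepsilon^{-3}$ on undirected networks; (*ii*) take time $n^{(3+\omega)/2+o(1)}\varepsilon^{-O(1)}$ on directed networks; (*iii*) allow any number of commodities; and (*iv*) meet these bounds in bit operations.

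## 1. Introduction

The operator of a road or communication network rarely has a single shipment to plan. Demand comes as a table with an entry for every pair of locations, and all entries compete for the same links. The basic planning question is how far this table can be scaled before some link must be overloaded. This is the *maximum concurrent flow* problem.

An algorithm for it should ideally have three properties:

1. *Accuracy.* The answer is within a factor $1+\varepsilon$ of the optimum.
2. *Generality.* The network may be dense, and every pair of vertices may carry demand.
3. *Subcubic time.* The input has at most about $n^2$ numbers, so the running time should be polynomially smaller than $n^3$.

The third is the difficult one. Even after commodities are grouped by origin, a flow has one variable for each of $mn$ origin–edge pairs.

### Related work

One line of work repeatedly sends flow along shortest paths under exponential edge prices [9, 10, 14]. For $k$ commodities it culminates in Mądry's bound of $\tilde O((m+k)n/\varepsilon^2)$ [17], which meets the $mn$ flow-decomposition barrier.

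A second line uses continuous optimization and pays for each of the $K$ origins separately. Following [15, 21], Sherman [22] obtained $\tilde O(mK/\varepsilon)$ for undirected networks. Chen, Graur and Sidford [5] obtained $m^{1+o(1)}K/\varepsilon$ for directed ones. At $K=n$, these bounds are again $mn$.

Other approaches give up one of the three properties. Haeupler et al. [11] come close to linear time on undirected networks, with a constant approximation factor. Van den Brand and Zhang [4] use fast matrix multiplication to reach high accuracy, at a cost of $k^{2.5}$ in the number of commodities. The latest solvers for packing programs [8] are nearly linear in the size of the constraint matrix, which is exponential for the path formulation.

We build on an idea from a different problem. Vu, Antonakopoulos and Mertikopoulos [26] learn traffic equilibria by exponential weights over exponentially many paths. They accumulate scores and rescale them by an adaptive learning rate, so each logit iterate factorizes and can be handled by weight-pushing [23]. Averages of iterates do not factorize. Their key observation is that only the *loads* of these averages are needed, and that these can be found by a backward "push" and a forward "pull". Their implementation makes one pass over the network per commodity. We use their principle, though not their acceleration, to serve all commodities in one pass.

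### Our contributions

To our knowledge, the following question has remained open:

> *Can multicommodity flow be approximated within $1+\varepsilon$ in truly subcubic time, on every network and for any number of commodities?*

We answer it positively, in two steps for undirected networks and a third for directed ones.

We first design EdgeWeight, in which every edge divides its capacity among the origins by exponential weights. It needs few rounds, but each round is cubic. Its temperatures are chosen so that the flow factorizes over a few groups of edges, with factors of small bit length. The second algorithm, EdgeLight, uses this to run the same rounds by matrix products.

**Informal version of Theorem 2.** *Undirected networks can be solved within $1+\varepsilon$ in time $O(n^{2.372}/\varepsilon^3)$.*

The third algorithm, HopLight, handles directed networks. It pushes and pulls over all short walks at once and sends long paths through a few hubs.

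**Informal version of Theorem 3.** *Directed networks can be solved within $1+\varepsilon$ in time $n^{2.686}\varepsilon^{-O(1)}$.*

| | Mądry [17] | Sherman [22] | Chen et al. [5] | EdgeLight | HopLight |
|---|---|---|---|---|---|
| Directed | yes | no | yes | no | yes |
| Time | $(m+k)n$ | $mK$ | $mK$ | $n^\omega$ | $n^\omega+n^{(\omega+1)/2}\sqrt{m+k}$ |
| Dense, all pairs | $n^3$ | $n^3$ | $n^3$ | $n^{2.372}$ | $n^{2.686}$ |

*Table 1: Running times for fixed $\varepsilon$, up to factors $n^{o(1)}$.*

Several ingredients are borrowed:

- Measuring residual demand on a family of cuts, removing it by repetition, and using entropic terms in the flow variables come from Sherman [21, 22].
- Exponentials and rounded lengths turn distance computations into matrix products in [28, 29]. Cuturi [7] batches transport problems in a similar way.
- Random hubs go back to [24].
- Flows on short paths were computed in few rounds in [3, 12].
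- The outer loop of HopLight follows [10, 20, 27].

We prove no lower bound. The earlier methods remain better for very sparse networks or very small $\varepsilon$.

### Paper outline

Section 2 sets up the problem. Section 3 analyzes EdgeWeight, and Section 4 makes it fast. Section 5 treats directed networks and is independent of Sections 3 and 4.

## 2. Problem setup

### 2.1. The network

An instance has three components.

1. **Graph.** $G=(V,E)$ is simple and (weakly) connected, either directed or undirected. It has integer capacities $c_e\in[1,U]$, where $U=n^{O(1)}$.
2. **Demands.** There are $k$ distinct pairs $(s_i,t_i)$, with $t_i\ne s_i$ reachable from $s_i$, and integer demands $d_i\in[1,U]$. The number of distinct origins is $K\le n$.
3. **Congestion.** A *routing* spreads each $d_i$ over walks from $s_i$ to $t_i$. The *load* of an edge is the traffic on it, counted with multiplicity and, if the edge is undirected, in both directions. The *congestion* is the largest ratio of load to capacity.

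We write $\mathrm{opt}$ for the least congestion of a routing. The maximum concurrent flow value is $1/\mathrm{opt}$.

### 2.2. Solutions and running time

To *solve* an instance is to output a number $\lambda\le(1+\varepsilon)\,\mathrm{opt}$ and an implicit description of a routing with congestion at most $\lambda$. In the undirected case, the description yields the flow of any one origin, to inverse-polynomial precision, in time $\tilde O(m\varepsilon^{-3})$. In the directed case, it allows a route for any commodity to be sampled in polynomial time.

We assume $1/n\le\varepsilon\le1/30$. It suffices to reach a factor $1+O(\varepsilon)$. The notation $\tilde O$ hides powers of $\log n$.

Long numbers are charged for their length. Two $n\times n$ integer matrices with $b$-bit entries can be multiplied in time $\tilde O(b)\,n^{\omega+o(1)}$, where $\omega<2.372$ [1]. If one of the three dimensions is $n^\kappa$, the exponent is denoted by $\omega(\kappa)$. It equals $2$ for $\kappa\le0.32$ [25].

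### 2.3. Three published tools

For $S\subset V$, let $c(\partial S)$ be the capacity of the cut defined by $S$. For $b\in\mathbb R^V$, let $b(S)=\sum_{v\in S}b(v)$.

**(T1) Cut hierarchies** [18, 19]. For undirected $G$, one can compute in time $\tilde O(m)$, with high probability, a laminar family $\mathcal S$ of nonempty proper subsets of $V$ with the following properties. It contains all singletons, and each vertex lies in $\tilde O(1)$ of its sets. Every zero-sum $b\in\mathbb R^V$ with $|b(S)|\le c(\partial S)$ for all $S\in\mathcal S$ is the net outflow of a flow with congestion at most $\alpha_0=\tilde O(1)$.

**(T2) Flow–cut gap** [2, 16]. For undirected $G$, suppose that the demand separated by each cut is at most the capacity of that cut. Then the demands can be routed with congestion $O(\log n)$.

**(T3) Minimum-cost flow** [6]. A minimum-cost circulation on $M$ arcs, with polynomially bounded integer costs and capacities, can be computed in time $M^{1+o(1)}$ with high probability.

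## 3. EdgeWeight: Exponential weights in undirected networks

### 3.1. Flows and residuals

Orient the edges arbitrarily. A *flow* is a family $f=(f^s)$ of $K$ vectors in $\mathbb R^E$, and its congestion is $\max_e\sum_s|f^s(e)|/c_e$. Let $Bf^s\in\mathbb R^V$ be the vector of net outflows of $f^s$.

For a family $b=(b^s)$ of zero-sum vectors, let $\mathrm{opt}(b)$ be the least congestion of a flow with $Bf=b$. Our instance corresponds to
$$b^s=\sum_{i:\,s_i=s}d_i(\mathbf 1_s-\mathbf 1_{t_i}).$$
Each $b^s$ has a single source, so path decomposition gives $\mathrm{opt}(b)=\mathrm{opt}$.

Fix $\mathcal S$ from (T1), put $N=|\mathcal S|\le2n$, and define
$$\|b\|=\max_{S\in\mathcal S}\frac{\sum_s|b^s(S)|}{c(\partial S)}.$$

**Proposition 1.** *There is $\alpha=\tilde O(1)$ such that $\|b\|\le\mathrm{opt}(b)\le\alpha\|b\|$ for every such family $b$.*

This is standard, and we prove it in Appendix A.

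### 3.2. The algorithm and its guarantee

For $e=(u,v)$, put $\chi_e(S)=\mathbf 1_S(u)-\mathbf 1_S(v)$. Given a tolerance $\delta\in(0,1]$, set
$$\theta=\frac{\delta}{8\log(2K)},\qquad \eta=\frac\delta{72},\qquad\zeta=\frac\delta{40}.$$

**Algorithm 1 (EdgeWeight).** Start with $A_0=0$, $\Theta_0=0$, $\hat r_0=0$, and $w_1$ uniform on $\mathcal S$. For $t=1,\dots,T$:

1. *Update the scores.* With $\sigma_t(S,s)=\operatorname{sign}\hat r_{t-1}(S,s)$, set
$$A_t(S)=A_{t-1}(S)+\frac{w_t(S)}{c(\partial S)},\qquad \Theta_t(S,s)=\Theta_{t-1}(S,s)+\frac{w_t(S)\sigma_t(S,s)}{c(\partial S)}.$$

2. *Set the temperatures.* Let $\ell_t(e)=\sum_S|\chi_e(S)|A_t(S)$ and $\tau_t(e)=\theta\,2^{\lceil\log_2\ell_t(e)\rceil}$.

3. *Share the capacities.* Let $Y_t(e,s)=\sum_S\chi_e(S)\Theta_t(S,s)$. Define a distribution $p_t(e)$ on the $2K$ pairs $(s,\pm)$, and a flow, by
$$p_t(e;s,\pm)\propto e^{\pm Y_t(e,s)/\tau_t(e)},\qquad f_t^s(e)=c_e\big[p_t(e;s,+)-p_t(e;s,-)\big].$$

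4. *Measure the residuals.* Let $r_t(S,s)=(b^s-Bf_t^s)(S)/c(\partial S)$. Obtain any $\hat r_t$ with $\|\hat r_t(S)-r_t(S)\|_1\le\zeta$ for all $S$.

5. *Reweigh the cuts.* Let $w_{t+1}$ be any distribution within $\ell_1$-distance $\zeta/3$ of the one proportional to $\exp\big(\eta\sum_{j\le t}\langle\sigma_j(S),\hat r_j(S)\rangle\big)$.

Output $\bar f=\frac1T\sum_tf_t$.

The tolerances in Steps 4 and 5 allow for finite precision. Every $f_t$, and hence $\bar f$, has congestion at most $1$.

**Theorem 1.** *For a suitable $T=O(\delta^{-2}\log^2(n/\delta))$, if $\mathrm{opt}(b)\le1$, then $\|b-B\bar f\|\le\delta$.*

**Per-iteration complexity.** As written, Step 3 handles $mK$ numbers, so one round may already be cubic. Section 4 removes this cost.

### 3.3. Proof of Theorem 1

#### 3.3.1. Sketch of proof

The edges have small regret against a feasible flow, because each temperature is a small multiple of the edge's total length. The same choice of temperature limits the total movement of each $p_t(e)$. Hence the signs of one residual predict the next residual well. The weights $w_t$ then turn a bound on average over cuts into a bound for every cut.

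#### 3.3.2. Proof with technical details

Put $r_0=0$ and $g_t(S)=\langle\sigma_t(S),r_t(S)\rangle$. Since $\|b\|\le1$ and $f_t$ has congestion at most $1$, we have $\|r_t(S)\|_1\le2$.

**Step 1: Regret of the edges.** Let $f_*$ route $b$ with congestion at most $1$, and put $y_t=Y_t-Y_{t-1}$. Since $(Bf^s)(S)=\sum_e\chi_e(S)f^s(e)$,
$$\langle w_t,g_t\rangle=\sum_e\sum_s y_t(e,s)\,\big[f_*^s(e)-f_t^s(e)\big].\tag{1}$$

Fix an edge $e$. For a distribution $p$, write $Y\cdot p=\sum_sY(e,s)[p(s,+)-p(s,-)]$, and let $H(p)\in[0,\log 2K]$ be its entropy. Define
$$M_t=\max_p\{Y_t\cdot p+\tau_tH(p)\},\qquad M_0=\tau_0=0.$$
The maximum is attained at $p_t$, and $\tau_t$ is nondecreasing. Therefore
$$M_t\le y_t\cdot p_t+M_{t-1}+(\tau_t-\tau_{t-1})\log 2K.$$
This is the usual be-the-leader argument [13]. Moreover,
$$M_T\ge\max_s|Y_T(e,s)|\ge\sum_sY_T(e,s)f_*^s(e)/c_e.$$
So, summed over $t$, the contribution of $e$ to (1) is at most
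$$c_e\tau_T(e)\log2K\le2\theta c_e\ell_T(e)\log2K.$$
Finally, $\sum_ec_e\ell_T(e)=\sum_Sc(\partial S)A_T(S)=T$, which gives
$$\sum_t\langle w_t,g_t\rangle\le\delta T/4.\tag{2}$$

**Step 2: Movement.** Since $w_t\le Nw_1$, we have $0<\ell_1(e)\le\ell_T(e)\le NT\ell_1(e)$. Thus $\tau_t(e)$ takes at most $J=2+\log_2(NT)$ values. Each change of temperature moves $p_t(e)$ by at most $2$ in $\ell_1$.

The logit map is $1$-Lipschitz from $\ell_\infty$ to $\ell_1$. Indeed, its derivative in a direction $v$ has $\ell_1$-norm $\mathbb E_p|v-\mathbb E_pv|\le\|v\|_\infty$. Also $|y_t(e,s)|\le\ell_t(e)-\ell_{t-1}(e)$.

While the temperature stays at $\theta2^j$, the length $\ell_t(e)$ grows by at most $2^{j-1}$. So $p_t(e)$ moves by at most $1/(2\theta)$ in total during that period.

For $t\ge2$,
$$\|r_t(S)-r_{t-1}(S)\|_1\le\sum_{e\in\partial S}\frac{c_e}{c(\partial S)}\|p_t(e)-p_{t-1}(e)\|_1.$$
The term for $t=1$ is at most $2$, and $\theta\le1/4$. Hence
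$$\sum_{t=1}^T\|r_t(S)-r_{t-1}(S)\|_1\le2J+\frac J{2\theta}\le\frac J\theta.\tag{3}$$

**Step 3: Regret of the cuts.** The gains $\langle\sigma_t(S),\hat r_t(S)\rangle$ lie in $[-3,3]$ and are within $\zeta$ of $g_t(S)$. The standard exponential-weights regret for such gains is at most $(\log N)/\eta+9\eta T$. Rounding $w_t$ adds at most $\zeta$ per round, and passing to $g_t$ adds at most $2\zeta$. With (2), every $S$ satisfies
$$\sum_tg_t(S)\le\frac{\log N}\eta+\Big(\frac\delta4+9\eta+3\zeta\Big)T.\tag{4}$$

**Step 4: Conclusion.** We have $\langle\sigma_t(S),\hat r_{t-1}(S)\rangle=\|\hat r_{t-1}(S)\|_1$. The triangle inequality then gives
$$\|r_t(S)\|_1\le g_t(S)+2\|r_t(S)-r_{t-1}(S)\|_1+2\zeta.$$
Average over $t$, and use (3), (4) and the convexity of the norm:
$$\|b-B\bar f\|\le\frac\delta4+9\eta+5\zeta+\frac1T\Big(\frac{\log N}\eta+\frac{2J}\theta\Big).$$
The first three terms sum to $\delta/2$. The last is at most $\delta/2$ for $T$ of the stated order. ∎

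## 4. EdgeLight: All origins in one pass

### 4.1. The push–pull subroutine

EdgeWeight uses $f_t$ only through the net outflows $Bf_t$. Likewise, the quality of $\bar f$ is determined by the average of these outflows. So it suffices to compute them, and the flows need never be formed.

**Proposition 2.** *Let $K\le n^\kappa$ with $\kappa\le1$, and let $\delta\ge n^{-O(1)}$. Given $A_t$ and $\Theta_t$, the table $Bf_t$ can be computed to any inverse-polynomial accuracy in time $n^{\omega(\kappa)+o(1)}/\delta$.*

*Proof.* We drop the index $t$. The sets of $\mathcal S$ containing a vertex $u$ form a chain $S_1(u)\supset S_2(u)\supset\cdots$. Put
$$X^j(u,s)=\sum_{i>j}\Theta(S_i(u),s).$$

Suppose that exactly $j$ sets contain both ends of $e=(u,v)$. These are the first $j$ sets of both chains, and all later sets in either chain separate $u$ from $v$. Since $|\Theta(S,s)|\le A(S)$,
$$Y(e,s)=X^j(u,s)-X^j(v,s),\qquad |X^j(u,s)|,\ |X^j(v,s)|\le\ell(e)\le\tau(e)/\theta.\tag{5}$$

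Group the edges by the pair $(j,\tau)$. There are $\tilde O(1)$ groups, because $1/(NmU)\le\ell(e)\le T$. Fix a group. For the endpoints $u$ of its edges, form the matrices
$$R_\pm(u,s)=\exp(\pm X^j(u,s)/\tau).$$

*Push.* Compute $Z=R_+R_-^\top+R_-R_+^\top$. By (5), $Z(u,v)$ is the normalizing constant of $p(e)$. Let $C$ be the symmetric matrix with $C(u,v)=c_e/Z(u,v)$ on the edges of the group, and zero elsewhere.

*Pull.* The net flow of origin $s$ from $u$ to $v$ is
$$C(u,v)\big[R_+(u,s)R_-(v,s)-R_-(u,s)R_+(v,s)\big].$$
Summing over $v$, the group contributes
$$R_+\circ(CR_-)-R_-\circ(CR_+)\tag{6}$$
to $Bf$, where $\circ$ is the entrywise product.

Each group therefore costs three products with dimensions $n,n,K$.

It remains to bound the precision. By (5), the entries of $R_\pm$ lie in $[e^{-1/\theta},e^{1/\theta}]$. All matrices being multiplied are nonnegative. Hence fixed-point numbers with $O(1/\theta+\log n)$ bits give both terms of (6) to any inverse-polynomial relative error. These terms are the gross outflow and the gross inflow, and the entries of each sum to at most $mU$. Their difference thus has inverse-polynomial absolute error. ∎

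The remaining steps of a round handle $\tilde O(nK+m)$ numbers of $\tilde O(1/\delta)$ bits. A complete run of EdgeWeight therefore takes time $n^{\omega(\kappa)+o(1)}\delta^{-3}$.

### 4.2. The algorithm and its guarantee

Let $\mathrm{Route}(b,\lambda,\delta)$ run EdgeWeight on $b/\lambda$ in this way and multiply the output by $\lambda$. The resulting flow $f$ has congestion at most $\lambda$. If $\lambda\ge\mathrm{opt}(b)$, then $\|b-Bf\|\le\delta\lambda$.

**Algorithm 2 (EdgeLight).** Put $\delta=\varepsilon/\alpha$.

1. *Search.* Consider the values $\lambda=(1+\varepsilon)^j\|b\|$, $j\ge0$, up to the first that exceeds $\alpha\|b\|$. To test $\lambda$, compute $f=\mathrm{Route}(b,\lambda,\delta)$ and estimate $\|b-Bf\|$ within $\delta\lambda$. Accept if the estimate is at most $2\delta\lambda$. By bisection, find an accepted $\lambda$ that is either the first value or follows a rejected one.

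2. *Clean up.* Put $b_1=b-Bf$ and $\gamma_1=3\delta\lambda$. While $2mU\gamma_j>\varepsilon\lambda$, add the flow $\mathrm{Route}(b_j,\alpha\gamma_j,1/(2\alpha))$, let $b_{j+1}$ be the new residual, and put $\gamma_{j+1}=\gamma_j/2$.

3. *Finish.* Route the last residual along a spanning tree.

**Theorem 2.** *With high probability, EdgeLight solves any undirected instance in time $n^{\omega+o(1)}\varepsilon^{-3}$. With at most $n^\kappa$ origins, the exponent $\omega$ improves to $\omega(\kappa)$.*

In particular, for fixed $\varepsilon$, a dense network with $n^{0.32}$ origins is solved in almost linear time.

### 4.3. Proof of Theorem 2

By Theorem 1, every $\lambda\ge\mathrm{opt}$ is accepted. By Proposition 1, the last value is at least $\mathrm{opt}$ and the first is at most $\mathrm{opt}$. So the search returns $\lambda\le(1+\varepsilon)\mathrm{opt}$, with $\|b_1\|\le\gamma_1$.

If $\|b_j\|\le\gamma_j$, then $\mathrm{opt}(b_j)\le\alpha\gamma_j$, and Theorem 1 gives $\|b_{j+1}\|\le\gamma_j/2$. The clean-up makes $O(\log n)$ calls. It adds congestion at most $2\alpha\gamma_1=6\varepsilon\lambda$.

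Since $\mathcal S$ contains the singletons, the last residual satisfies
$$\sum_{s,v}|b_j^s(v)|\le2mU\gamma_j\le\varepsilon\lambda.$$
The spanning tree thus adds congestion at most $\varepsilon\lambda$. The total flow routes $b$ exactly, with congestion at most $(1+7\varepsilon)\lambda$.

The residuals $b_j$ are known only approximately. However, EdgeWeight reads its input only through $\hat r_t$, and all $\gamma_j$ are at least $\lambda n^{-O(1)}$. So Proposition 2 supplies the accuracy that Step 4 of Algorithm 1 requires.

There are $O(\log n)$ calls to Route in all, which gives the running time. The stored scores, temperatures and normalizing constants form the implicit description. From them, the flow of one origin is evaluated edge by edge. ∎

## 5. HopLight: Directed networks

In a directed network, a small residual may be impossible to route. We therefore work with walks, which conserve flow exactly. The notation of Sections 3 and 4 is not carried over.

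**Theorem 3.** *With high probability, HopLight (Algorithm 4) solves any directed instance in time*
$$\big(n^\omega+n^{(\omega+1)/2}\sqrt{m+k}\big)\,n^{o(1)}\varepsilon^{-O(1)}\ \le\ n^{(3+\omega)/2+o(1)}\varepsilon^{-O(1)}.$$

For fixed $\varepsilon$, this is polynomially below $(m+k)n$ as soon as $m+k\ge n^{1.38}$.

### 5.1. Plans and hubs

Since $\mathrm{opt}\in[1/(mU),kU]$, we can bisect over polynomially many rational guesses, scale the capacities by the guess, and clear denominators. It then suffices to find, when $\mathrm{opt}\le1$, a routing with a certified congestion of $1+O(\varepsilon)$. The data remain polynomially bounded integers.

A *plan* is a pair $(x,r)\in\mathbb R_+^E\times\mathbb R_+^k$, together with an implicit flow on walks that delivers $r_i$ units of commodity $i$ and has loads at most $x$. Plans can be added and scaled. Given arc prices $y\ge0$ and rewards $z\ge0$, the *surplus* of a plan is
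$$\operatorname{val}(x,r)=\langle z,r\rangle-\langle y,x\rangle.$$

Assume $\mathrm{opt}\le1$. Fix a feasible routing on at most $m+k$ simple paths, for example a basic solution of the path program.

Let $h=2^L$ with $2\le h\le n$. Make each vertex a *hub* independently with probability $\min\{1,C(\log n)/h\}$, for a large constant $C$. With high probability there are $\tilde O(n/h)$ hubs, and each of the fixed paths with more than $h$ arcs contains one.

The fixed routing then splits into a part $(x_0^*,r_0^*)$ on paths with at most $h$ arcs and, for each hub $v$, a part $(x_v^*,r_v^*)$ on paths through $v$. These satisfy
$$\sum_jx_j^*\le c,\qquad\sum_jr_j^*=d.\tag{7}$$
We construct an oracle to compete with each part.

**Proposition 3.** *For a hub $v$, one can find in time $(m+k)^{1+o(1)}$ a plan with $x\le2c$, $r\le d$, nonnegative surplus, and*
$$\operatorname{val}(x,r)\ge\operatorname{val}(x_v^*,r_v^*)-\tfrac\varepsilon n\big(\langle y,c\rangle+\langle z,d\rangle\big).$$

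*Proof.* Take two copies $G',G''$ of $G$, with costs $y$ and capacities $c$. Add arcs $t_i'\to s_i''$ with cost $-z_i$ and capacity $d_i$. Add an arc $v''\to v'$ with cost $0$ and capacity $\sum_id_i$.

Consider a circulation with $r_i$ units on $t_i'\to s_i''$. In $G''$ it carries these amounts from the origins to $v$, and in $G'$ from $v$ to the destinations. It therefore defines a plan, with $x$ the sum of the two copies, whose surplus is minus its cost. Routes can be sampled as in [26], by following arcs in proportion to their flow, forward from $s_i''$ and backward from $t_i'$.

Conversely, cutting its paths at $v$ turns $(x_v^*,r_v^*)$ into such a circulation.

Round $y$ up and $z$ down to multiples of
$$\frac{\varepsilon(\langle y,c\rangle+\langle z,d\rangle)}{n(\sum_ec_e+\sum_id_i)},$$
and apply (T3). Rounding only lowers surpluses, and it lowers that of $(x_v^*,r_v^*)$ by at most the stated error. The zero circulation is feasible, so the surplus found is nonnegative. ∎

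### 5.2. Pushing and pulling over all short walks

Exponential weights over walks with $h$ arcs would need numbers of about $h$ bits. We instead split each walk at a midpoint and soften the minimum at a scale proportional to the distance. The resulting nested power mean is known in economics as a nested CES function. Put
$$\beta=\lceil4L\log n/\varepsilon\rceil,\qquad\rho=\frac1{2(\beta+1)L},\qquad\vartheta=\frac\varepsilon{4(\beta+1)L^2}.$$

Let $a$ be positive arc lengths whose ratios are polynomially bounded. Let $D^0(u,v)$ be the length of the arc $(u,v)$, or $\infty$ if there is none. Set $D^l(u,u)=0$ for all $l$. For $u\ne v$ and $l\ge1$, define
$$D^l(u,v)=\Big(\sum_wS_w^{-\beta}\Big)^{-1/\beta},\qquad S_w=D^{l-1}(u,w)+D^{l-1}(w,v).$$
Each finite $D^l(u,v)$ is smooth, nondecreasing and homogeneous of degree one in $a$.

The algorithm computes $\hat D^l$ and $\hat S_w$ by the same recursion, rounding every finite positive $\hat D^l$ up to a power of $1+\vartheta$.

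A *level-$l$ walk* from $u$ to $v\neq u$ picks a midpoint $w$ with probability $\pi(w)\propto\hat S_w^{-\beta-1}$. It then joins level-$(l-1)$ walks from $u$ to $w$ and from $w$ to $v$. A level-$0$ walk is an arc, and a walk from a vertex to itself is empty.

Write $D=D^L$ and $\hat D=\hat D^L$. Let $\mu_{uv}(e)$ be the expected number of traversals of $e$ by the level-$L$ walk.

**Proposition 4.**

*(a) $D\le\hat D\le(1+\varepsilon)D$, and $D(u,v)\le a(P)$ for every $u$–$v$ walk $P$ with at most $h$ arcs.*

*(b) If $D(u,v)<\infty$, then $\langle a,\mu_{uv}\rangle\le(1+\varepsilon)D(u,v)$.*

*(c) Let $a\le a'\le(1+\rho)a$, and let $D'$ correspond to $a'$. If $D(u,v)<\infty$, then*
$$D(u,v)+\tfrac12\langle a'-a,\mu_{uv}\rangle\le D'(u,v)\le2D(u,v).$$

*(d) In time $n^{\omega+o(1)}\varepsilon^{-O(1)}$, one can compute $\hat D$ and upper estimates, within a factor $1+\varepsilon$, of:*

- *(push) $\sum_{e\in F}\mu_{uv}(e)$ for all pairs, given a set of arcs $F$;*
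- *(pull) $\sum_{i\in I}d_i\mu_{s_it_i}(e)$ for all arcs, given a set $I$ of commodities with finite $D$.*

*Proof.* (a) By monotonicity and homogeneity, the roundings compound to at most $(1+\vartheta)^{L+1}\le1+\varepsilon$. The second claim follows by induction from $D^l(u,v)\le\min_wS_w$.

(b) Put $\gamma_w=\partial D^l(u,v)/\partial S_w=(D^l(u,v)/S_w)^{\beta+1}$. The numbers $(D^l(u,v)/S_w)^\beta$ sum to one, so convexity gives
$$\sum_w\gamma_w\ge n^{-1/\beta}\ge e^{-\varepsilon/(4L)}.$$
Since $S_w\le\hat S_w\le(1+\vartheta)^LS_w$,
$$\pi(w)\le e^{\varepsilon/(4L)}\frac{\gamma_w}{\sum_{w'}\gamma_{w'}}\le e^{\varepsilon/(2L)}\gamma_w.$$
The derivatives $\partial D^l/\partial a_e$ and the expected traversal counts agree at level $0$. They obey the same linear recursion, with coefficients $\gamma_w$ and $\pi(w)$ respectively. After $L$ levels,
$$\mu_{uv}(e)\le e^{\varepsilon/2}\,\partial D(u,v)/\partial a_e.\tag{8}$$
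Euler's identity for homogeneous functions now gives (b).

(c) On the segment from $a$ to $a'$, every $D^l$ and $S_w$ stays between its initial value and $1+\rho$ times that value. This gives the upper bound. It also shows that each $\gamma_w$ keeps at least a fraction $(1+\rho)^{-\beta-1}\ge e^{-1/(2L)}$ of its initial value. By (8), $\partial D(u,v)/\partial a_e$ stays above
$$e^{-1/2-\varepsilon/2}\mu_{uv}(e)\ge\mu_{uv}(e)/2.$$
Integrating along the segment gives the lower bound.

(d) Scale $a$ so that its least entry is $1$. The finite positive entries of $\hat D^{l-1}$ then lie in $[1/2,n^{O(1)}]$, so they take $\tilde O(1/\vartheta)$ values.

For each finite value $\xi$, including $0$, let $I_\xi$ be the $0/1$ matrix of its positions. Below, sums range over pairs with $\xi+\xi'>0$, and $\kappa_{\xi\xi'}=(\xi+\xi')^{-\beta-1}$. Diagonal entries, and entries with $\hat D^l=\infty$, are discarded from the results.

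The product $I_\xi I_{\xi'}$ counts the midpoints whose two legs have values $\xi$ and $\xi'$. These counts determine $\hat D^l$ and the normalizing constants
$$Z=\sum\kappa_{\xi\xi'}I_\xi I_{\xi'}.$$

To push, let $N^0$ be the indicator matrix of $F$ and compute, with entrywise division,
$$N^l=\Big(\sum\kappa_{\xi\xi'}\big[(I_\xi\circ N^{l-1})I_{\xi'}+I_\xi(I_{\xi'}\circ N^{l-1})\big]\Big)\Big/Z.$$
Then $N^l(u,v)$ is the expected number of traversals of $F$ by a level-$l$ walk.

To pull, let $M^L$ be the demand matrix and compute
$$M^{l-1}=\sum\kappa_{\xi\xi'}\big[I_\xi\circ\big((M^l/Z)I_{\xi'}^\top\big)+I_{\xi'}\circ\big(I_\xi^\top(M^l/Z)\big)\big].$$
The two terms are the demands passed to first and second legs, so $M^0$ is the load matrix.

This takes $\tilde O(\vartheta^{-2})$ products of nonnegative matrices. All nonzero entries lie between $n^{-O(\beta L)}$ and $n^{O(\beta L)}$. Hence $\tilde O(1/\varepsilon)$ bits give the required relative accuracy. ∎

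### 5.3. The oracle for short paths

We first treat a class $I$ of commodities with rewards in $(\Delta,2\Delta]$. Write $D_i$, $\hat D_i$ and $\mu_i$ for the quantities of the pair $(s_i,t_i)$.

**Algorithm 3.** Delete the arcs with $y_e>2\Delta$. Give the others a toll $q_e=\varepsilon\Delta/h$, and declare all of $I$ *active*. For $t=1,\dots,T=\lceil32h/(\rho\varepsilon^2)\rceil$:

1. Compute $\hat D$ for $a=y+q$. Permanently deactivate each $i$ with $\hat D_i>(1-4\varepsilon)z_i$.
2. Pull the active demands. *Mark* the arcs whose estimated load exceeds $16c_e/\varepsilon$. Marks last for this step only.
3. Push the marked set. Call an active commodity *clear* if its estimate is at most $\varepsilon$.
4. Pull the clear demands. Let $x^t$ be the estimated load on unmarked arcs, and zero elsewhere. Let $r_i^t=(1-\varepsilon)d_i$ for clear $i$, and zero otherwise.
5. Multiply the toll of each marked arc by $1+\rho$.

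Output $\frac2{\varepsilon T}\sum_t(x^t,r^t)$.

The full oracle ignores commodities with $z_i\le\varepsilon\langle z,d\rangle/\sum_jd_j$. The others fall into $O(\log n)$ classes. It runs Algorithm 3 on each class and adds the outputs.

**Proposition 5.** *In time $h\,n^{\omega+o(1)}\varepsilon^{-O(1)}$, this oracle returns a plan with $x\le Wc$ and $r\le Wd$, where $W=O(\varepsilon^{-2}\log n)$. Its surplus is nonnegative, and*
$$\operatorname{val}(x,r)\ge\operatorname{val}(x_0^*,r_0^*)-8\varepsilon\langle z,d\rangle.$$

*Proof.* Consider one class.

*Validity and size.* The walk of a clear commodity avoids all marked arcs with probability at least $1-\varepsilon$. Send $(1-\varepsilon)d_i$ units along this walk, conditioned on avoiding them. The load is at most $d_i\mu_i(e)$ on unmarked arcs and zero on marked ones. Hence $(x^t,r^t)$ is a plan. Since $x^t\le(1+\varepsilon)16c/\varepsilon$, the output of the class satisfies $x\le64c/\varepsilon^2$ and $r\le2d/\varepsilon$.

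*Time.* A marked arc has load at least $1$, so Proposition 4(b) gives $a_e\le4\Delta\sum_id_i$. The ratios of the lengths therefore stay polynomially bounded, and Proposition 4(d) applies at every step.

*Surplus obtained.* By Proposition 4(a,b), a clear commodity contributes at least
$$d_iz_i\big[(1-\varepsilon)-(1+\varepsilon)^2(1-4\varepsilon)\big]\ge\varepsilon d_iz_i$$
to $\operatorname{val}(x^t,r^t)$. In particular, the surplus is nonnegative.

While $i$ is active, $D_i\le2\Delta$. By Proposition 4(c), the total increase of $D_i$ over the steps in which $i$ is active is thus at most $4\Delta$.

If $i$ is active but not clear, it traverses more than $\varepsilon/2$ marked arcs in expectation. Each of these lengthens by at least $\rho\varepsilon\Delta/h$. By Proposition 4(c), $D_i$ then grows by at least $\rho\varepsilon^2\Delta/(4h)$. This can happen at most $T/2$ times.

Call $i$ a *survivor* if it is never deactivated. A survivor is clear in at least $T/2$ steps, so the output has surplus at least
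$$\sum_{i\text{ survivor}}z_id_i.$$
This is at least the survivors' share of $\operatorname{val}(x_0^*,r_0^*)$.

*Surplus missed.* Let $Q_e$ be the total increase of $q_e$, with $Q_e=0$ on deleted arcs. When $i$ is deactivated, $D_i>(1-5\varepsilon)z_i$. The initial tolls on a path with at most $h$ arcs total at most $\varepsilon z_i$. So, by Proposition 4(a), every such $s_i$–$t_i$ path $P$ satisfies
$$z_i-y(P)\le6\varepsilon z_i+Q(P).$$
If $P$ uses a deleted arc, the left side is negative and the inequality still holds. Since $x_0^*\le c$ and $r_0^*\le d$, the share of the deactivated commodities in $\operatorname{val}(x_0^*,r_0^*)$ is at most
$$6\varepsilon\sum_{i\in I}z_id_i+\langle c,Q\rangle.$$

A marked arc has true load at least $8c_e/\varepsilon$. By Proposition 4(c), a step that takes $q$ to $q'$ therefore satisfies
$$\langle c,q'-q\rangle\le\frac\varepsilon8\sum_{i\text{ active}}d_i\langle q'-q,\mu_i\rangle\le\frac\varepsilon4\sum_{i\text{ active}}d_i(D_i'-D_i).$$
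Summing over the steps gives
$$\langle c,Q\rangle\le\varepsilon\Delta\sum_{i\in I}d_i\le\varepsilon\sum_{i\in I}z_id_i.$$

Each class thus loses at most $7\varepsilon\sum_{i\in I}z_id_i$. The ignored commodities account for at most $\varepsilon\langle z,d\rangle$ more. ∎

### 5.4. Pseudo-code of HopLight

Take $W\ge2$ from Proposition 5. Put $\eta=\varepsilon/W$ and $R=\lceil\log(m+k)/(\eta\varepsilon)\rceil$.

**Algorithm 4 (HopLight).** Give each arc a weight $u_e=1$ and each commodity a weight $u_i=1$. Repeat for $R$ rounds:

1. Call the short-path oracle and then the oracle of each hub. Each call uses the current values
$$y_e=(1+\varepsilon)u_e/c_e,\qquad z_i=(1-\varepsilon)u_i/d_i.$$
After a call returns $(x,r)$, update
$$u_e\leftarrow u_ee^{\eta x_e/c_e},\qquad u_i\leftarrow u_ie^{-\eta r_i/d_i}.$$

2. Multiply all arc weights by $e^{-\eta}$ and all commodity weights by $e^\eta$.

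Output $(\bar x,\bar r)$, the sum of all returned plans divided by $R$.

### 5.5. Proof of Theorem 3

For $0\le s\le\varepsilon$, we have $e^s-1\le(1+\varepsilon)s$ and $1-e^{-s}\ge(1-\varepsilon)s$. So each call lowers the total weight by at least $\eta\operatorname{val}(x,r)\ge0$.

Let $\Phi$ be the total weight at the start of a round. Let $\Phi_E$ and $\Phi_D$ be the totals over arcs and over commodities after its last call. Then $\Phi_E+\Phi_D\le\Phi$.

During the calls, prices only rise and rewards only fall. Evaluate each part $(x_j^*,r_j^*)$ at the prices and rewards of its own call. By (7), these surpluses sum to at least $(1-\varepsilon)\Phi_D-(1+\varepsilon)\Phi_E$. The errors in Propositions 3 and 5 total at most $10\varepsilon\Phi$. Therefore
$$\Phi_E+\Phi_D\le\Phi+\eta(\Phi_E-\Phi_D)+11\eta\varepsilon\Phi.$$
These estimates have enough slack to allow $y$ and $z$ to be computed with relative error $\varepsilon^2$.

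After Step 2, the total weight is
$$e^{-\eta}\Phi_E+e^\eta\Phi_D\le\Phi_E+\Phi_D-\eta(\Phi_E-\Phi_D)+\eta^2\Phi\le(1+12\eta\varepsilon)\Phi.$$
After $R$ rounds, every weight is thus at most $(m+k)e^{12\eta\varepsilon R}\le e^{13\eta\varepsilon R}$. The final weights are
$$u_e=e^{\eta R(\bar x_e/c_e-1)},\qquad u_i=e^{\eta R(1-\bar r_i/d_i)}.$$
It follows that
$$\bar x\le(1+13\varepsilon)c,\qquad\bar r\ge(1-13\varepsilon)d.\tag{9}$$

Rescaling each commodity to its demand gives a routing with congestion $1+O(\varepsilon)$. Condition (9) can be checked directly, so it serves as the acceptance test in the bisection.

There are $R=\tilde O(\varepsilon^{-4})$ rounds. By Propositions 3 and 5, each takes time
$$\big(h\,n^\omega+(m+k)\,n/h\big)\,n^{o(1)}\varepsilon^{-O(1)},$$
whether or not the guess is feasible. Choosing $h$ as a power of two within a factor $2$ of $\max\{2,\sqrt{(m+k)/n^{\omega-1}}\}$ gives the stated bound. ∎

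## Appendix A. Proof of Proposition 1

Any flow that routes $b$ sends at least $\sum_s|b^s(S)|$ across $\partial S$. This is the lower bound.

For the upper bound, let $\|b\|\le1$. View $\mathcal S\c\{V\}$ as a tree whose leaves are the vertices, and give the edge above $S$ capacity $c(\partial S)$. Route each $b^s$ in this tree and decompose it into leaf-to-leaf paths. The total load above $S$ is $\sum_s|b^s(S)|$, so the resulting pair demands fit in the tree.

Fix $X\subset V$, and let $F$ be the value of a maximum flow in the tree from the leaves in $X$ to the other leaves. By the max-flow min-cut theorem, the pair demand separated by $X$ is at most $F$.

The net outflows $b'$ of this maximum flow satisfy $b'(X)=F$ and $|b'(S)|\le c(\partial S)$ for all $S\in\mathcal S$. By (T1), $F\le\alpha_0c(\partial X)$.

Hence (T2) routes all pair demands in $G$ with congestion $O(\alpha_0\log n)$. Regrouping them by $s$ routes $b$. ∎

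## References

1. J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
2. Y. Aumann, Y. Rabani. An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm. *SIAM J. Comput.*, 1998.
3. B. Awerbuch, R. Khandekar, S. Rao. Distributed algorithms for multicommodity flow problems via approximate steepest descent framework. SODA 2007.
4. J. van den Brand, D. Zhang. Faster high accuracy multi-commodity flow from single-commodity techniques. FOCS 2023.
5. L. Chen, A. Graur, A. Sidford. Accelerated approximate optimization of multi-commodity flows on directed graphs. STOC 2025.
6. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
7. M. Cuturi. Sinkhorn distances: Lightspeed computation of optimal transport. NIPS 2013.
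8. J. Diakonikolas, G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
9. L. Fleischer. Approximating fractional multicommodity flow independent of the number of commodities. *SIAM J. Discrete Math.*, 2000.
10. N. Garg, J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. *SIAM J. Comput.*, 2007.
11. B. Haeupler, D. E. Hershkowitz, J. Li, A. Roeyskoe, T. Saranurak. Low-step multi-commodity flow emulators. STOC 2024.
12. B. Haeupler, D. E. Hershkowitz, T. Saranurak. Maximum length-constrained flows and disjoint paths: Distributed, deterministic, and fast. STOC 2023.
13. A. Kalai, S. Vempala. Efficient algorithms for online decision problems. *J. Comput. Syst. Sci.*, 2005.
14. G. Karakostas. Faster approximation schemes for fractional multicommodity flow problems. *ACM Trans. Algorithms*, 2008.
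15. J. Kelner, Y. T. Lee, L. Orecchia, A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. SODA 2014.
16. N. Linial, E. London, Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica*, 1995.
17. A. Mądry. Faster approximation schemes for fractional multicommodity flow problems via dynamic graph algorithms. STOC 2010.
18. R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016.
19. H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
20. T. Radzik. Fast deterministic approximation for the multicommodity flow problem. *Math. Program.*, 1997.
21. J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
22. J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
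23. E. Takimoto, M. Warmuth. Path kernels and multiplicative updates. *J. Mach. Learn. Res.*, 2003.
24. J. Ullman, M. Yannakakis. High-probability parallel transitive-closure algorithms. *SIAM J. Comput.*, 1991.
25. V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. New bounds for matrix multiplication: From alpha to omega. SODA 2024.
26. D. Q. Vu, K. Antonakopoulos, P. Mertikopoulos. Routing in an uncertain world: Adaptivity, efficiency, and equilibrium. arXiv:2201.02985, 2022.
27. N. Young. Sequential and parallel algorithms for mixed packing and covering. FOCS 2001.
28. G. Yuval. An algorithm for finding all shortest paths using $N^{2.81}$ infinite-precision multiplications. *Inf. Process. Lett.*, 1976.
29. U. Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. *J. ACM*, 2002.
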